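\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{{\rm X}}
\newcommand{\Z}{{\rm Z}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\one}{\mathbf 1}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
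\newtheorem{remark}[theorem]{Remark}

\title[Manifolds with $L^1$-small Ricci deficit]{Comparison estimates and RCD limits for\\ manifolds with $L^1$-small Ricci deficit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed $n$-manifolds whose Ricci curvature is at least $K$ up to an error that is small in $L^1$, with no assumption on diameter, volume or Sobolev constants. We prove that, after a conformal change with factor $L^2$-close to one, such a manifold is close to an $\RCD(K,n)$ space around most of its points. This takes the limit theory for integral Ricci bounds from the range $p>n/2$ to the optimal exponent $p=1$. We deduce a Myers' theorem and a spectral convergence theorem. The proof reintegrates a Riccati equation along rays that carry a bounded flux.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
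A lower bound $\Ric\ge K$ on an $n$-dimensional Riemannian manifold has consequences of two kinds. It yields comparison theorems, such as those of Bishop-Gromov and Myers. It also yields a compactness theory, whose limits were described by Cheeger and Colding \cite{CC97} and belong to the class of $\RCD(K,n)$ spaces. When the bound holds only up to a deficit that is small in $L^p$, the known picture depends on the exponent:
\begin{itemize}
\item if $p>n/2$, both the comparison theorems and the compactness theory \emph{survive};
\item if $n\ge3$ and $p\le n/2$, both \emph{fail} in their usual form.
\end{itemize}

In the first range, the comparison estimates are due to Gallot, Petersen-Wei, Petersen-Sprouse and Aubry \cite{Gal88,PW97,PS98,Aub07}. They were recently extended to nonsmooth spaces by Caputo, Nobili and Rossi \cite{CNR25}. Limit spaces were studied in \cite{PW01,TZ16,DWZ18}, and Ketterer \cite{Ket21} proved that they satisfy the curvature-dimension condition when the deficit tends to zero. There is a parallel theory under Kato bounds \cite{CMT24}.

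In the second range, counterexamples were given in \cite{Gal88,Yan92,Aub07}. For $p<n/2$ the reason is simple: a handle of size $r$ contributes only $r^{n-2p}$ to the curvature integral. One can thus join distant points, or take connected sums, at almost no cost.

This leaves open whether a small deficit below the critical exponent imposes any metric structure at all. The question matters because the curvature estimates that come from integral identities, as in K\"ahler geometry or along the Ricci flow, are typically in $L^1$ or $L^2$ whatever the dimension. Beyond surfaces \cite{Shi99}, the results we know of need much additional structure. Mondino and Ryborz \cite{MR25} treat a fixed metric of class $C^0\cap W^{1,2}$. For K\"ahler approximations of a singular K\"ahler-Einstein space, the $\RCD$ property was obtained in \cite{Sze24,CCH25} from $L^p$ bounds with $p>2-2/n$ ($n$ being the real dimension). Guo, Song and Sturm \cite{GSS26} then proved it for all compact K\"ahler-Einstein spaces with log terminal singularities, by Ricci entropy estimates. In that setting the limit is given in advance, it is smooth on a dense open set, and Sobolev inequalities are available. Here we answer the question for arbitrary closed manifolds and for all $p\ge1$.

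\medskip
\noindent\textbf{Setting and main results}. Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge2$, and $\mm=\Vol_g/\Vol_g(M)$. Let $k(x)$ be the lowest eigenvalue of the Ricci tensor at $x$. For $K\in\R$, the \emph{averaged deficit} is
\[
\delta_K(M)\coloneqq\int_M(K-k)^+\,\d\mm .
\]
It is bounded by the averaged $L^p$ deficit for every $p\ge1$, and by the Kato norm of the deficit. For a continuous $\xi\ge1$, let $\sfd_\xi$ be the distance of the conformal metric $\xi^2g$. We fix a distance $\mathbb D$ that metrizes pointed measured Gromov convergence \cite{GMS15}. Our first main result is the following structure theorem.

\begin{theorem}\label{thm:main}
For every $n\ge2$, $K\in\R$ and $\eps>0$ there is $\delta>0$ with the following property. If $\delta_K(M)\le\delta$, then there are a smooth function $\xi\ge1$ and a closed set $\mathcal G\subset M$ with
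\[
\|\xi-1\|_{L^2(\mm)}\le\eps,\qquad \mm(M\setminus\mathcal G)\le\eps,
\]
such that for every $x\in\mathcal G$ there is a pointed $\RCD(K,n)$ space $(\X,\sfd,\mu,\bar x)$ with $\mu(B_1(\bar x))=1$ and
\[
\mathbb D\Big(\Big(M,\sfd_\xi,\frac{\mm}{\mm(B_1(x))},x\Big),(\X,\sfd,\mu,\bar x)\Big)\le\eps .
\]
Here $B_1(x)$ is the unit ball of $\sfd_\xi$.
\end{theorem}

In words, shortcuts of negligible size and regions of negligible volume are the only obstructions. There is no loss in $K$ or in $n$, and collapsing is allowed. The factor $\xi$ serves to close the shortcuts, and $\X$ still describes the original metric: the heat flows of $g$ converge to the heat flow of $\X$ (Theorem \ref{thm:limit}). The statement is false with $\xi\equiv1$ when $n\ge3$, and it is false for every exponent $p<1$ (Remark \ref{rem:sharp}). Discarding shortcuts before passing to the limit is familiar from stability problems for scalar curvature \cite{LNN23,DS25}.

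\medskip
Our second result concerns $K>0$. A long chain of round spheres joined by thin necks has a small deficit, so the diameter cannot be bounded. We show that every manifold with a small deficit decomposes in a similar way.

\begin{theorem}\label{thm:myers}
For every $n\ge2$, $K>0$ and $\eps>0$ there is $\delta>0$ with the following property. If $\delta_K(M)\le\delta$, then there are finitely many disjoint open sets $\Omega_i\subset M$ with
\[
\sum_i\mm(\Omega_i)\ge1-\eps,\qquad \sum_i\mathcal H_g^{n-1}(\partial\Omega_i)\le\eps\,\Vol_g(M),\qquad {\rm diam}_g(\Omega_i)\le\pi\sqrt{\tfrac{n-1}{K}}+\eps .
\]
Moreover, for some smooth $\xi\ge1$ with $\|\xi-1\|_{L^2(\mm)}\le\eps$, each $(\Omega_i,\sfd_\xi,\mm/\mm(\Omega_i))$ is within Gromov-Prokhorov distance $\eps$ of an $\RCD(K,n)$ space.
\end{theorem}

This is the counterpart for $p=1$ of the diameter estimates in \cite{Aub07} and \cite[Thm.\ 1.2]{CNR25}.

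\medskip
Our last result is a global compactness theorem. A diameter bound says little when handles are free, so we replace it by a logarithmic Sobolev inequality
\begin{equation}\label{eq:LSI}
\int u^2\log u^2\,\d\mm\le A\int|\nabla u|^2\,\d\mm\qquad\text{whenever }\int u^2\,\d\mm=1 .
\end{equation}
Under a pointwise Ricci lower bound, bounds on $A$ and on the diameter are equivalent.

\begin{theorem}\label{thm:spectral}
Let $(M_j,g_j)$ be $n$-manifolds with $\delta_K(M_j)\to0$ that satisfy \eqref{eq:LSI} with a common constant $A$. Up to a subsequence, there are smooth $\xi_j\ge1$ with $\|\xi_j-1\|_{L^2(\mm_j)}\to0$ such that $(M_j,\sfd_{\xi_j},\mm_j)$ converges in the measured Gromov sense to a compact $\RCD(K,n)$ space $\X$. For every $l\in\N$, the $l$-th eigenvalue of the Laplacian of $g_j$ converges to that of $\X$.
\end{theorem}

If $\X$ is a point, its non-trivial eigenvalues are understood to be $+\infty$. We obtain $\delta$ by compactness, so it is not explicit. We make no claim about convergence of the unnormalized volumes.

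\medskip
\noindent\textbf{Reintegration along rays of bounded flux}. Our basic estimate is related to the scheme of \cite{CNR25}, which builds on the localization method \cite{Kla17,CM17}. There one decomposes the space into rays, studies a Riccati inequality with variable curvature on each ray, and reintegrates an error term that is linear in the measure. In \cite[Prop.\ 4.3]{CNR25} the deficit is multiplied by a power of the mean curvature excess. Absorbing this unbounded weight is what requires $p>n/2$.

As in \cite{CNR25}, we keep the error term linear in the measure. In place of the rays of a distance function, we use the flow lines of a flux-limited diffusion. The weight that multiplies the deficit is then bounded by construction, and only the $L^1$ norm appears (Proposition \ref{prop:riccati}). This gives the sharp gradient estimates for the heat flow up to small errors (Proposition \ref{prop:heat}). Flux-limited diffusions go back to \cite{Ros92,Bre03}, and the idea that congestion bends geodesics through a conformal factor comes from congested transport \cite{CJS08}. Inequality \eqref{eq:reint} below is a Riemannian relative of the decay of Fisher information for $1$-homogeneous diffusions \cite{CS24}.

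These estimates have an exceptional set that depends on the function, so they do not control distances by themselves. To handle many functions at once, we apply them to a sparse random sum and argue by induction on the scale. This gives a doubling property at most points (Section \ref{sec:doubling}). The limit is built in Section \ref{sec:limit}, and Section \ref{sec:conseq} contains the applications.

\section{Preliminaries}
We write $a\wedge b=\min\{a,b\}$, $a^+=\max\{a,0\}$, $K^-=(-K)^+$ and $f=(K-k)^+$. Unless another measure is indicated, integrals and the norms $\|\cdot\|_p$ refer to $\mm$. Gradients and Laplacians on $M$ always refer to $g$, so that $|\nabla\sfd_\xi(z,\cdot)|\le\xi$.

\subsection{Resolvent and heat flow}
Let $J_\tau=(1-\tau\Delta)^{-1}$ and $P_t=e^{t\Delta}$. These operators preserve positivity, constants and integrals. Replacing $g$ by $g/\tau$ turns $J_\tau$ into $J_1$ and multiplies $K$ and $\delta_K(M)$ by $\tau$. The Fisher information
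\[
I(h)=\int\frac{|\nabla h|^2}{h}=4\int|\nabla\sqrt h|^2
\]
is subadditive. If $u>0$ is of class $C^2$ and $\sqrt h$ is Lipschitz, an integration by parts gives Picone's inequality
\begin{equation}\label{eq:picone}
-\int h\,\frac{\Delta u}{u}\le\int|\nabla\sqrt h|^2 .
\end{equation}
We set $a_t=\int_0^te^{2Ks}\,\d s$ and $b_t=\int_0^ta_s\,\d s$, and
\[
Q_t(h)\coloneqq a_t|\nabla P_th|^2+\tfrac2n b_t(\Delta P_th)^2-\tfrac12P_t(h^2)+\tfrac12(P_th)^2 .
\]
By the spectral theorem, $Q_t$ is a quadratic map from $L^2$ to $L^1$, bounded by a constant that depends only on $t$ and $K$.

\subsection{RCD spaces}\label{sec:RCD}
Let $(\X,\sfd)$ be complete and separable, and let $\mu$ be a boundedly finite measure with full support. For a Lipschitz function $\varphi$, put $\lip\varphi(y)=\lim_{r\downarrow0}\Lip(\varphi|_{B_r(y)})$. The Cheeger energy $\Ch(h)=\int|Dh|^2\,\d\mu$ is the lower semicontinuous envelope in $L^2(\mu)$ of $\int(\lip\varphi)^2\,\d\mu$, where $\varphi$ ranges over the set $\Lip_{bs}(\X)$ of boundedly supported Lipschitz functions. It does not change if $\X$ is isometrically embedded in a larger space, and $|D\varphi|\le\lip\varphi$, see \cite{AGS13,GMS15}.

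By \cite{AGS15,EKS15,AMS19}, together with \cite{CM21,Li24}, the space is $\RCD(K,n)$ if and only if:
\begin{itemize}
\item[(R1)] $\mu(B_R(\bar x))\le Ce^{CR^2}$ for some $\bar x$ and $C$, and all $R$;
\item[(R2)] $\Ch$ is a quadratic form;
\item[(R3)] every bounded $h$ with $\Ch(h)<\infty$ and $|Dh|\le1$ has a $1$-Lipschitz representative;
\item[(R4)] the weak Bochner inequality ${\sf BE}(K,n)$ holds.
\end{itemize}
Assume (R2), and let $S_t$ be the semigroup of $\Ch$. By \cite[Cor.\ 2.3]{AGS15}, (R4) is equivalent to
\begin{equation}\label{eq:BE}
a_t|DS_th|^2+\tfrac2nb_t(\Delta S_th)^2\le\tfrac12S_t(h^2)-\tfrac12(S_th)^2\qquad\forall\,h\in L^2(\mu),\ t>0,
\end{equation}
and it implies
\begin{equation}\label{eq:locP}
\tfrac12S_t(h^2)-\tfrac12(S_th)^2\le e^{-2Kt}a_t\,S_t(|Dh|^2)\qquad\text{if }\Ch(h)<\infty .
\end{equation}
These spaces satisfy the theorems of Bishop-Gromov and Myers, and their spheres are negligible. The pointed ones with $\mu(B_1(\bar x))=1$ form a $\mathbb D$-compact class.

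\subsection{Convergence of spaces and functions}\label{sec:conv}
We follow \cite{GMS15}. Pointed measured Gromov convergence of $(\X_j,\sfd_j,\mu_j,x_j)$ to $(\X,\sfd,\mu,\bar x)$ means that all the spaces embed isometrically in a complete separable space $\Z$ in such a way that $x_j\to\bar x$, and $\int\varphi\,\d\mu_j\to\int\varphi\,\d\mu$ for all bounded continuous $\varphi$ with bounded support. A sequence has a convergent subsequence if two conditions hold:
\begin{itemize}
\item for each $R>0$, the numbers $\mu_j(B_R(x_j))$ stay away from $0$ and $\infty$;
\item for all $R,r>0$, the ball $B_R(x_j)$ is covered, up to measure $r$, by a bounded number of $r$-balls.
\end{itemize}
We say that $h_j\in L^2(\mu_j)$ converges \emph{strongly} to $h\in L^2(\mu)$ if for every $\eta>0$ there is $\varphi\in\Lip_{bs}(\Z)$ with $\|h-\varphi\|_{L^2(\mu)}+\limsup_j\|h_j-\varphi\|_{L^2(\mu_j)}<\eta$. Scalar products pass to strong limits. Every $h$ is a strong limit, and the $h_j$ can be taken uniformly bounded if $h$ is bounded.

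\section{Comparison estimates along rays of bounded flux}
\subsection{Reintegration of the Riccati equation}
The next result is the only quantitative use of curvature in the paper.

\begin{proposition}\label{prop:riccati}
Assume $K^-\le1/2$. Let $L>0$, let $h$ be smooth with $0<h\le8$, and set
\[
\mathcal Q=I(h)+\int h+L^2\delta_K(M).
\]
There is a smooth $v$ with $\min h\le v\le\max h$ such that, for $w=|\nabla\log v|$ and $C=C(n)$:
\begin{itemize}
\item[\rm i)] $v-\Delta v=h$ on $\{w<L\}$;
\item[\rm ii)] $\int_{\{w<L\}}v\,|\nabla^2\log v|^2+\int v\,w^2(w\wedge L)^2\le C\mathcal Q$;
\item[\rm iii)] $\|v-J_1h\|_{W^{1,2}}^2\le C\mathcal Q/L^2$.
\end{itemize}
\end{proposition}

\begin{proof}
\textsc{Step 1: The rays}. Take $\rho_0\colon[0,\infty)\to[0,2L]$ smooth, concave and non-decreasing, with $\rho_0(s)=s$ on $[0,L]$. For $\eps\in(0,1)$, put $\rho(s)=(1-\eps)\rho_0(s)+\eps s$, and $F(p)=\int_0^{|p|}\rho$ for $p\in TM$. Then $F$ is smooth and
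\[
s\wedge L\le\rho(s)\le s,\qquad \eps\le D^2F\le1,\qquad \tfrac12\rho(|p|)^2\le F(p)\le\tfrac12|p|^2 .
\]
We solve for $v=e^\phi$ the equation
\begin{equation}\label{eq:flux}
v-\dv(vV)=h,\qquad V=DF(\nabla\phi).
\end{equation}
Note that $|V|=\rho(w)$, and that \eqref{eq:flux} is equivalent to
\begin{equation}\label{eq:flux2}
\dv V+\langle V,\nabla\phi\rangle=1-he^{-\phi}.
\end{equation}
This equation is uniformly elliptic, with quadratic growth in the gradient. The maximum principle gives $\min h\le v\le\max h$. A priori $C^{1,\alpha}$ and higher estimates follow \cite[Ch.\ 13 and 15]{GT}. The linearized operator is invertible, because its zeroth order coefficient is $-he^{-\phi}<0$. The continuity method along $1-s+sh$, $s\in[0,1]$, therefore gives a smooth solution. It satisfies i) and $\int v=\int h$.

Testing \eqref{eq:flux} with $\phi$ bounds $\eps\int vw^2\le\int v\rho(w)w$ independently of $\eps$. Since $|V|^2\le8L^2+2\eps^2w^2$ and $f$ is bounded, we can fix $\eps$ so small that
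\begin{equation}\label{eq:weight}
\int f\,v|V|^2\le64L^2\delta_K(M)+\int h .
\end{equation}

\noindent\textsc{Step 2: Reintegration}. Along each flow line of $V$, the expansion $\dv V$ satisfies the Riccati equation
\begin{equation}\label{eq:ric}
V(\dv V)+\tr(\nabla V\circ\nabla V)+\Ric(V,V)=\dv(\nabla_VV).
\end{equation}
We integrate it against $v\,\mm$. The right-hand side contributes $-\int v\langle\nabla_VV,\nabla\phi\rangle$. Differentiating \eqref{eq:flux2} gives
\[
V(\dv V)=-V(h/v)-\langle\nabla_VV,\nabla\phi\rangle-V(F(\nabla\phi)),
\]
so the terms with the acceleration $\nabla_VV$ cancel. Using \eqref{eq:flux}, we get
\begin{align*}
\int v\big(\tr(\nabla V\circ\nabla V)+\Ric(V,V)\big)&=\int vV(h/v)+\int vV(F(\nabla\phi))\\
&=\int h\langle V,\nabla\log h-\nabla\phi\rangle+\int(h-v)F(\nabla\phi).
\end{align*}
By convexity, $F(\nabla\phi)+\langle V,\nabla\log h-\nabla\phi\rangle\le F(\nabla\log h)$. Hence
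\begin{equation}\label{eq:reint}
\int vF(\nabla\phi)+\int v\big(\tr(\nabla V\circ\nabla V)+\Ric(V,V)\big)\le\int hF(\nabla\log h)\le\tfrac12I(h).
\end{equation}
We have $\Ric(V,V)\ge-(\frac12+f)|V|^2$ and $\frac12|V|^2\le F(\nabla\phi)$. Thus \eqref{eq:weight} yields $\int v\tr(\nabla V\circ\nabla V)\le C\mathcal Q$.

\noindent\textsc{Step 3: Conclusion}. The endomorphism $\nabla V=D^2F\circ\nabla^2\phi$ is the product of a positive definite and a symmetric one, so its eigenvalues are real. Therefore $\tr(\nabla V\circ\nabla V)\ge(\dv V)^2/n$. On $\{w<L\}$ this trace equals $|\nabla^2\phi|^2$. Moreover, \eqref{eq:flux2} gives $w(w\wedge L)\le1+|\dv V|$. This proves ii).

Finally, $z=v-J_1h$ solves $z-\Delta z=\dv(vV-\nabla v)$. Testing with $z$, we obtain
\[
\|z\|_{W^{1,2}}^2\le\|vV-\nabla v\|_2^2\le8\int_{\{w>L\}}vw^2\le C\mathcal Q/L^2 .\qedhere
\]
\end{proof}

\begin{remark}\rm
On $\{w>0\}$, the function $\phi$ has unit gradient for the metric $w^2g$, and the flow lines of $V$ are its transport rays in that metric. The passage from \eqref{eq:ric} to \eqref{eq:reint} thus plays the role of the localization and reintegration in \cite{CNR25}. Since $V$ is smooth, no disintegration theorem is needed.\fr
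\end{remark}

\subsection{Gradient estimates for the heat flow}
Consider a sequence of $n$-manifolds with $\delta_K(M_j)\to0$. We mostly omit the index $j$. For sequences of functions on $M_j$, we write $U\preceq U'$ if $\|(U-U')^+\|_1\to0$. The operators $J_\tau$ preserve this relation. The following are approximate forms of estimates of Bakry-Ledoux \cite{BL06} and Hamilton \cite{Ham93}.

\begin{proposition}\label{prop:heat}
For all $t>0$ and $\sigma\in(0,1]$, as $j\to\infty$,
\begin{gather}
\sup_{|h|\le1}\|Q_t(h)^+\|_1\to0,\label{eq:BL}\\
\sup_{\sigma\le h\le8}\Big\|\Big(|\nabla P_1h|-a_1^{-1/2}\,P_1h\,\sqrt{\log(8/P_1h)}\Big)^+\Big\|_2\to0.\label{eq:Ham}
\end{gather}
\end{proposition}

\begin{proof}
We treat two cases. In the first, $\Phi(u)=u^2/2$ and $\nu=2/n$. In the second, $\Phi(u)=u\log u$ and $\nu=0$. Put $Y(u)=\Phi''(u)|\nabla u|^2$, which is a convex function of $(u,\nabla u)$. We claim that, for every sequence with $\sigma\le h\le8$,
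\begin{equation}\label{eq:claim}
\Phi(P_th)+a_tY(P_th)+\nu b_t(\Delta P_th)^2\preceq P_t\Phi(h).
\end{equation}
The first case gives \eqref{eq:BL}, since $Q_t(h+2)=Q_t(h)$. The second gives \eqref{eq:Ham}, since $P_1(h\log h)\le P_1h\cdot\log8$. In this proof, constants do not depend on $j$.

\noindent\textsc{Step 1: One resolvent step}. Fix $\tau>0$ with $\tau K^-\le1/2$. Let $h$ be smooth and bounded in $W^{1,2}$, with $\sigma\le h\le8$. We show that $\hat u=J_\tau h$ satisfies
\begin{equation}\label{eq:onestep}
Y(\hat u)\preceq J_\tau\big[Y(h)-2K\tau Y(\hat u)-\nu\tau(\Delta\hat u)^2\big].
\end{equation}
By scaling, we may take $\tau=1$. Apply Proposition \ref{prop:riccati} with $L=L_j\to\infty$ chosen so that $L_j^2\delta_K(M_j)\to0$. Then $\mathcal Q$ is bounded and $v-\hat u\to0$ in $W^{1,2}$. Write $Y=Y(v)$, which is comparable to $w^2$. By ii), for small $\eta>0$,
\begin{equation}\label{eq:tail}
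\limsup_j\int_{\{Y>1/\eta\}}Y\le C\eta .
\end{equation}
It follows that $Y-Y(\hat u)\to0$ in $L^1$. Also $(v-h)^2-(\Delta\hat u)^2\to0$ in $L^1$.

Let $Y'(v)[z]=\frac{\d}{\d s}\big|_{s=0}Y(v+sz)$. In both cases, Bochner's formula reads
\[
\Delta Y-Y'(v)[\Delta v]=\frac{2}{\Phi''(v)}\,|\nabla^2\Phi'(v)|^2+2\Phi''(v)\,\Ric(\nabla v,\nabla v).
\]
On $\{w<L\}$ we have $\Delta v=v-h$, so convexity gives $Y'(v)[\Delta v]\ge Y-Y(h)$. On this set, therefore,
\[
Y-\Delta Y\le Y(h)-2(K-f)Y-\nu(v-h)^2 .
\]
Choose a smooth concave non-decreasing $\Theta$ that is constant near infinity, with $\Theta(y)=y$ for $y\le1/\eta$ and $y|\Theta''(y)|\le\eta$. For large $j$, the function $\Theta(Y)$ is constant in a neighborhood of $\{w\ge L\}$. Hence, on all of $M_j$,
\[
(1-\Delta)\Theta(Y)\le Y(h)-2KY-\nu(v-h)^2+{\rm err},
\]
where
\[
{\rm err}=CY\one_{\{Y>1/\eta\}}+2fY\Theta'(Y)+|\Theta''(Y)|\,|\nabla Y|^2 .
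\]
The first term is controlled by \eqref{eq:tail}. The second tends to zero in $L^1$, because $y\Theta'(y)$ is bounded. The third has integral at most $C\eta$, by ii) and the inequality $|\nabla Y|^2\le CY(|\nabla^2\log v|^2+w^4)$. We apply $J_1$, let $j\to\infty$, and then let $\eta\downarrow0$. This gives \eqref{eq:onestep}.

\noindent\textsc{Step 2: Iteration}. Now let $h$ be as in \eqref{eq:claim}, and fix $s_0\in(0,t)$. For $s\in[0,t-s_0]$ put
\[
u_s=P_{s_0+s}h,\qquad W_s=\Phi(u_s)+a_sY(u_s)+\nu b_s(\Delta u_s)^2 .
\]
Let $\tau=(t-s_0)/N$ with $N$ large, and let $\hat u=J_\tau u_s$. Convexity gives
\[
\Phi(\hat u)\le J_\tau[\Phi(u_s)-\tau Y(\hat u)],\qquad(\Delta\hat u)^2\le J_\tau[(\Delta u_s)^2].
\]
We combine these inequalities with \eqref{eq:onestep}, using $a'=1+2Ka$ and $b'=a$. With $a,b,a',b'$ evaluated at $s+\tau$, the result is
\begin{equation}\label{eq:comb}
\Phi(\hat u)+aY(\hat u)+\nu b(\Delta\hat u)^2\preceq J_\tau\big[\Phi(u_s)+aY(u_s)+\nu b(\Delta u_s)^2-\tau a'Y(\hat u)-\tau\nu b'(\Delta\hat u)^2\big].
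\end{equation}
By the spectral theorem, $\hat u-u_s=O(\tau)$ and $\hat u-u_{s+\tau}=O(\tau^2)$ in the norm $\|\cdot\|_2+\|\Delta\cdot\|_2$, uniformly in $j$ and $s$. For $u\in\{u_s,u_{s+\tau}\}$ we also have
\[
\limsup_j\|Y(\hat u)-Y(u)\|_1\le C\limsup_j\|\hat u-u\|_{W^{1,2}},
\]
with $C$ independent of $s$ and $\tau$. This is clear in the first case. In the second it holds because $|\nabla u|^2\preceq C$, by \eqref{eq:claim} in the first case, which we complete first.

So, up to errors of asymptotic $L^1$ norm $O(\tau^2)$, the left-hand side of \eqref{eq:comb} is $W_{s+\tau}$ and the bracket is $W_s$. After $N$ steps,
\[
\limsup_j\big\|\big(W_{t-s_0}-J_\tau^N\Phi(u_0)\big)^+\big\|_1\le C\tau .
\]
As $N\to\infty$, we have $J_\tau^N\to P_{t-s_0}$ in the operator norm of $L^2$, uniformly in $j$. Since $\Phi(u_0)\le P_{s_0}\Phi(h)$, we get $W_{t-s_0}\preceq P_t\Phi(h)$. Letting $s_0\downarrow0$ proves \eqref{eq:claim}.
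\end{proof}

\section{Doubling at most points}\label{sec:doubling}
\subsection{Technical lemmas}
We work with approximate partitions of unity of the following kind. Put $c_0=2e^4$.

\begin{definition}[System of cells]
A \emph{system of cells} is a finite family of weights $\lambda_i>0$ and non-zero functions $h_i\colon M\to[0,1]$, with $\sqrt{h_i}$ Lipschitz, such that
\[
\sum_i\lambda_ih_i\le1,\qquad\sum_i\lambda_i\one_{\{h_i>0\}}\le c_0 .
\]
Its \emph{mass}, \emph{energy} and \emph{spread} are
\[
\mathbf M=\sum_i\lambda_i\int h_i,\qquad\mathbf E=\sum_i\lambda_i\int|\nabla\sqrt{h_i}|^2,\qquad\mathbf S_\xi=\sum_i\lambda_i\min_{z\in M}\int\sfd_\xi(z,\cdot)\,h_i .
\]
\end{definition}

The same quantities are defined for a finite family of Lipschitz functions $\psi_i\ge0$, with $\psi_i^2$ in place of $\lambda_ih_i$.

\begin{lemma}\label{lem:split}
If $\sum_i\psi_i^2\le1$, there is a system of cells whose mass is arbitrarily close to that of $(\psi_i)$, whose energy is at most a universal multiple of that of $(\psi_i)$, and whose spreads are not larger.
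\end{lemma}

\begin{proof}
Take a Lipschitz $\theta\ge0$ that vanishes outside $(-1,1)$ and satisfies $\sum_{l\in\mathbb Z}\theta^2(\cdot-l)=1$. Define $\lambda_{il}=e^{2l+2}$ and $\lambda_{il}h_{il}=\psi_i^2\,\theta^2(\log\psi_i-l)$. For each $i$, at most two of the $h_{il}$ are positive at a given point, and these satisfy $\psi_i^2\le\lambda_{il}\le e^4\psi_i^2$ there. It suffices to keep a large finite number of the non-zero $h_{il}$.
\end{proof}

The next lemma turns an estimate for one function into an estimate for a whole system.

\begin{lemma}[Sampling]\label{lem:sampling}
Let $(\lambda_i,h_i)$ be a system of cells and let $\sigma\in(0,1]$. Let $N_i$ be independent Poisson variables with means $\sigma\lambda_i/2$, and put $H=\sigma+\sum_iN_ih_i$. Then
\begin{equation}\label{eq:moments}
\E\int H\le2\sigma,\qquad\E\,I(H)\le2\sigma\mathbf E,\qquad\E\|(H-8)^+\|_2^2\le C\sigma^8 .
\end{equation}
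Let $T$ be $J_1$ or $P_1$, and let $u_i=Th_i$. If $G(y,z)\ge0$ is non-decreasing in $y$ and non-increasing in $z$, then at every point
\begin{equation}\label{eq:transfer}
\sum_{i\,:\,u_i>\sigma}\lambda_i\,G\big(\tfrac12|\nabla u_i|,3u_i\big)\le\frac6\sigma\,\E\,G(|\nabla TH|,TH).
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from linearity and subadditivity. At a given point, $N=\sum_iN_i\one_{\{h_i>0\}}$ is Poisson with mean at most $c_0\sigma$. We have $((H-8)^+)^2\le((N-7)^+)^2\le N(N-1)\cdots(N-7)$, and this gives the third bound.

For \eqref{eq:transfer}, fix a point. Write $U=\sum_iN_iu_i$ and $\Gamma=G(|\nabla U|,\sigma+U)=G(|\nabla TH|,TH)$. Since $\E U\le\sigma/2$, the event $\{U\le\sigma\}$ has probability at least $1/2$. One of $|\nabla U+\nabla u_i|$ and $|\nabla U|$ is at least $\frac12|\nabla u_i|$. So, on this event and for $u_i>\sigma$,
\[
G\big(\tfrac12|\nabla u_i|,3u_i\big)\le G(|\nabla U+\nabla u_i|,\sigma+U+u_i)+\Gamma .
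\]
We multiply by $\frac{\sigma\lambda_i}{2}\one_{\{U\le\sigma\}}$, take expectations and sum. The Poisson identity $\frac{\sigma\lambda_i}2\,\E\,\Psi(N_i+1)=\E\,N_i\Psi(N_i)$ gives
\[
\frac\sigma4\sum_{u_i>\sigma}\lambda_iG\big(\tfrac12|\nabla u_i|,3u_i\big)\le\E\Big[\Gamma\sum_{u_i>\sigma}N_i\one_{\{U-u_i\le\sigma\}}\Big]+\E\Gamma\sum_{u_i>\sigma}\frac{\sigma\lambda_i}2 .
\]
The first sum on the right is at most $1$, because all its terms vanish when $\sum_{u_i>\sigma}N_i\ge2$. The second is at most $1/2$, because $\sum_i\lambda_iu_i\le1$.
\end{proof}

We now show that smoothing a system lowers its energy and loses little mass.

\begin{lemma}\label{lem:smoothing}
Assume $K^-\le1/2$ and $\delta_K(M)\le\sigma^9$, where $\sigma\in(0,1/2]$. Let $(\lambda_i,h_i)$ be a system of cells with $\mathbf E\le\Lambda$, where $\Lambda\ge1$. Put $u_i=J_1h_i$ and $\psi_i=\sqrt{\lambda_i}\,(\sqrt{u_i}-\sqrt\sigma)^+$. Then $\sum_i\psi_i^2\le1$, and the energy, mass and spread of $(\psi_i)$ satisfy
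\[
\mathbf E'\le C(n)\big(\sqrt\Lambda+\sigma^2\Lambda\big),\qquad\mathbf M'\ge\mathbf M-\frac{C(n,\Lambda)}{|\log\sigma|^{3/2}},\qquad\mathbf S'_\xi\le\mathbf S_\xi+2\|\xi\|_2\sqrt{\mathbf E'} .
\]
\end{lemma}

\begin{proof}
Clearly $\sum_i\psi_i^2\le\sum_i\lambda_iu_i\le1$. Let $G(y,z)=(y^4/z^3)\wedge(\sigma^{-2}y^2/z)$.

\noindent\textsc{Step 1: The random sum}. Let $H$ be as in Lemma \ref{lem:sampling}, and let $u=J_1H\ge\sigma$. Smoothing $H\wedge8$ by the heat flow, we find a smooth $h$ with values in $[\sigma,8]$ such that
\[
\int h\le\int H,\qquad I(h)\le I(H)+\sigma,\qquad\|H-h\|_2^2\le\|(H-8)^+\|_2^2+\sigma^8 .
\]
Apply Proposition \ref{prop:riccati} to $h$ with $L=\sigma^{-4}$, and put $\mathcal R=\|v-u\|_{W^{1,2}}^2$. By iii), $\mathcal R\le C\sigma^8\mathcal Q+2\|H-h\|_2^2$. Hence \eqref{eq:moments} gives $\E[\mathcal Q+\sigma^{-7}\mathcal R]\le C\sigma\Lambda$. Next,
\[
G(|\nabla u|,u)\le16\,G(|\nabla v|,u)+16\sigma^{-3}|\nabla(u-v)|^2 .
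\]
Outside $\Sigma=\{u<v/2\}$ we have $G(|\nabla v|,u)\le8vw^2(w\wedge L)^2$. On $\Sigma$ we have $G(|\nabla v|,u)\le8\sigma^{-3}vw^2$ and $v\le2(v-u)^2/\sigma$. Splitting $\Sigma$ at the level $w=L$, and using ii) and the Cauchy-Schwarz inequality, we find
\[
\int_\Sigma vw^2\le C\sqrt{\mathcal Q\mathcal R/\sigma}+C\sigma^8\mathcal Q .
\]
Altogether, $\int G(|\nabla u|,u)\le C(\mathcal Q+\sigma^{-7}\mathcal R)$.

\noindent\textsc{Step 2: Energy}. Let $w_i=|\nabla\log u_i|$. By Step 1 and \eqref{eq:transfer},
\[
\sum_i\lambda_i\int_{\{u_i>\sigma\}}u_iw_i^2\,(w_i\wedge\sigma^{-1})^2\le C\Lambda .
\]
Put $\mathcal N(s)=\sum_i\lambda_i\int_{\{u_i<s\}}u_i\le1$. Splitting at the level $w_i=\sigma^{-1}$, we obtain for all $s\in(\sigma,\infty]$
\begin{equation}\label{eq:lowlevel}
\sum_i\lambda_i\int_{\{\sigma<u_i<s\}}u_iw_i^2\le C\big(\sqrt{\Lambda\,\mathcal N(s)}+\sigma^2\Lambda\big).
\end{equation}
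For $s=\infty$ the left-hand side is $4\mathbf E'$.

\noindent\textsc{Step 3: Mass}. Since $h_i/u_i=1-\Delta u_i/u_i$, \eqref{eq:picone} gives $\sum_i\lambda_i\int h_i^2/u_i\le2\Lambda$. By the Cauchy-Schwarz inequality, $\sum_i\lambda_i\int_{\{u_i<s\}}h_i\le\sqrt{2c_0\Lambda s}$.

Let $s\in[\sqrt\sigma,1)$. We test $u_i-\Delta u_i=h_i$ with $1\wedge\big((\log(s/u_i))^+/|\log s|\big)$. This function equals $1$ on $\{u_i\le s^2\}$ and $0$ on $\{u_i\ge s\}$. By \eqref{eq:lowlevel},
\[
\mathcal N(s^2)\le\sqrt{2c_0\Lambda s}+\frac{C}{|\log s|}\big(\sqrt{\Lambda\,\mathcal N(s)}+\sigma^2\Lambda\big).
\]
We use this first with $s=\sigma^{1/8}$ and then with $s=\sigma^{1/4}$, and get $\mathcal N(\sqrt\sigma)\le C(n,\Lambda)|\log\sigma|^{-3/2}$. Let $\Theta(z)=((\sqrt z-\sqrt\sigma)^+)^2$, so that $\psi_i^2=\lambda_i\Theta(u_i)$. For $z\ge\sqrt\sigma$ we have $z-\Theta(z)\le2\sigma^{1/4}z$. As $\int u_i=\int h_i$, we conclude that $\mathbf M-\mathbf M'\le\mathcal N(\sqrt\sigma)+2\sigma^{1/4}$.

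\noindent\textsc{Step 4: Spread}. The function $\Theta$ is convex and of class $C^{1,1}$. Hence, weakly,
\[
\Theta(u_i)-\Delta\Theta(u_i)\le\Theta(u_i)+\Theta'(u_i)(h_i-u_i)\le\Theta(h_i)\le h_i .
\]
We test with $\lambda_i\sfd_\xi(z_i,\cdot)$, where $z_i$ is optimal for $h_i$, and sum over $i$. This gives $\mathbf S'_\xi\le\mathbf S_\xi+2\int\xi\sum_i\psi_i|\nabla\psi_i|$. The Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\subsection{Decomposition into cells}
\begin{proposition}\label{prop:cells}
There are $\delta_0\in(0,1)$ and $C>0$, depending only on $n$, with the following property. Let $\tau,\delta>0$ satisfy $\tau K^-\le1/2$ and $\tau\delta_K(M)\le\delta\le\delta_0$. Then there is a system of cells such that
\[
\mathbf E\le C/\tau,\qquad\mathbf M\ge1-C|\log\delta|^{-1/2},\qquad\mathbf S_\xi\le C\sqrt\tau\,\|\xi\|_2\quad\text{for every continuous }\xi\ge1 .
\]
\end{proposition}

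It is essential that the system does not depend on $\xi$.

\begin{proof}
Let $\tau_l=4^{-l}\tau$. Take $l$ so large, depending on $M$, that the $g$-balls of radius $r=\sqrt{\tau_l}$ are convex and almost Euclidean. Choose $\psi_i$ with $\sum_i\psi_i^2=1$ and $\sum_i|\nabla\psi_i|^2\le C/r^2$, subordinate to a cover by such balls with overlap at most $C$. On each ball $B$, the segment inequality \cite{CC96} provides $z\in B$ with $\int_B\sfd_\xi(z,\cdot)\le Cr\int_B\xi$. By Lemma \ref{lem:split}, we get a system of cells with mass arbitrarily close to $1$, spread at most $C\sqrt{\tau_l}\,\|\xi\|_2$, and energy at most $\Lambda/\tau_l$. Here $\Lambda=\Lambda(n)$ is a large constant.

Suppose that we have a system with energy at most $\Lambda/\tau_{l+1}$, for some $l\ge0$. In the metric $g/\tau_l$, its energy is at most $4\Lambda$, and the deficit is at most $\sigma_l^9\coloneqq4^{-l}\delta$. We apply Lemmas \ref{lem:smoothing} and \ref{lem:split} in this metric, and scale back. The new system has energy at most
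\[
C\big(\sqrt\Lambda+\sigma_l^2\Lambda\big)/\tau_l\le\Lambda/\tau_l,
\]
provided we first choose $\Lambda$ large and then $\delta_0$ small. The mass drops by at most $C(l+|\log\delta|)^{-3/2}$, and the spread grows by at most $C\sqrt{\tau_l}\,\|\xi\|_2$. We descend to $l=0$ and sum these errors.
\end{proof}

\subsection{Proof of the doubling estimate}
We write $B_r^\xi(x)$ for the open balls of $\sfd_\xi$.

\begin{proposition}\label{prop:doubling}
Let $\delta_K(M_j)\to0$. There are continuous $\xi^0_j\ge1$ with $\|\xi_j^0-1\|_2\to0$ and with the following property. Let $r,\eta>0$, and let $\xi_j\ge1$ be continuous with $\limsup_j\|\xi_j\|_2<2$. Then there are Borel sets $D_j(r,\eta)\subset M_j$, of measure at least $1-\eta$ for large $j$, and a constant $C=C(n,K,r,\eta)$, such that for each $R>0$ and all large $j$
\[
\mm_j\big(B_R^{\xi^0_j}(x)\big)\le Ce^{CR^2}\,\mm_j\big(B_r^{\xi_j}(x)\big)\qquad\forall\,x\in D_j(r,\eta).
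\]
\end{proposition}

\begin{proof}
For each rational $\tau>0$ with $\tau K^-\le1/2$ and for large $j$, fix a system of cells on $M_j$ as in Proposition \ref{prop:cells}, with mass tending to $1$. Put $u_i=P_1h_i\in(0,1]$ and $\varphi_i=\sqrt{\log(e/u_i)}\ge1$.

\noindent\textsc{Step 1: The conformal factor}. Let $\omega(z)=a_1^{-1/2}z\sqrt{\log(8e/z)}$ for $z\le8$, and $\omega(z)=\omega(8)$ for $z\ge8$. This function is non-decreasing. Let $G(y,z)=((y-\omega(z))^+)^2$ and $G_i=G(\frac12|\nabla u_i|,3u_i)$. Since $\log(8/3)<1$,
\begin{equation}\label{eq:gradphi}
|\nabla\varphi_i|\le c+\sqrt{G_i}/u_i,\qquad c=5a_1^{-1/2}.
\end{equation}
Take $H$ as in Lemma \ref{lem:sampling}. We apply \eqref{eq:Ham} to $H\wedge8$, and use $\|\nabla P_1(H-8)^+\|_2\le\|(H-8)^+\|_2$. This gives $\limsup_j\E\int G(|\nabla P_1H|,P_1H)\le C\sigma^8$. By \eqref{eq:transfer},
\[
\limsup_j\sum_i\lambda_i\int_{\{u_i>\sigma\}}G_i\le C\sigma^7 .
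\]
The left-hand side can only grow as $\sigma$ decreases, so it is zero for every $\sigma$. Hence the functions
\[
\Big(\sum_i\lambda_i\gamma_i^2\Big)^{1/2},\qquad\text{where }\gamma_i=\sigma^{-1}\one_{\{u_i\ge\sigma\}}\sqrt{G_i},
\]
have continuous majorants that tend to zero in $L^2$. By a diagonal argument, we find $\xi_j^0\ge1$, tending to $1$ in $L^2$, that for each rational pair $(\tau,\sigma)$ dominates these functions when $j$ is large.

\noindent\textsc{Step 2: Good indices}. Let $S\ge1$. Call the index $i$ \emph{good at $x$} if
\[
\varphi_i(x)\le S\qquad\text{and}\qquad\int h_i\le S\,\mm(B_r^\xi(x)).
\]
We estimate the set of the other pairs $(i,x)$ for the measure $\lambda_ih_i(x)\,\d\mm(x)$.

By \eqref{eq:picone}, $\frac{\d}{\d t}\int h_i\log(P_th_i+s)\ge-\int|\nabla\sqrt{h_i}|^2$ for every $s>0$. We integrate over $t\in[0,1]$, let $s\downarrow0$ and sum. This gives $\sum_i\lambda_i\int h_i\varphi_i^2\le1+c_0+\mathbf E$. So the pairs with $\varphi_i(x)>S$ have measure at most $C(1+1/\tau)/S^2$.

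Let $z_i$ be optimal points for $\mathbf S_\xi$. The pairs with $\sfd_\xi(z_i,x)\ge r/2$ have measure at most $C\sqrt\tau/r$. For the remaining bad pairs, $x\in B^\xi_{r/2}(z_i)$ and $\mm(B^\xi_{r/2}(z_i))<S^{-1}\int h_i$. These have measure at most $1/S$.

We choose $\tau$ small and then $S$ large, so that the good pairs have measure at least $1-\eta/2$ for large $j$. As $\sum_i\lambda_ih_i\le1$, the set
\[
D_j(r,\eta)=\Big\{x:\sum_{i\text{ good at }x}\lambda_ih_i(x)\ge\tfrac12\Big\}
\]
has measure at least $1-\eta$.

\noindent\textsc{Step 3: Conclusion}. Given $R$, put $S'=S+(c+2)R$ and fix a rational $\sigma<e^{-S'^2}$. Let $x\in D_j(r,\eta)$, and let $\ell\ge1/2$ be the total weight of the indices that are good at $x$. Join $x$ to a point $y\in B_R^{\xi^0}(x)$ by a curve $\alpha$ with $\int_\alpha\xi^0<R$. For large $j$, Minkowski's inequality gives $\sum_i\lambda_i(\int_\alpha\gamma_i)^2\le R^2$. Thus $\int_\alpha\gamma_i\le2R$, except for indices of total weight at most $1/4\le\ell/2$.

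For the other good indices, \eqref{eq:gradphi} shows that $\varphi_i\le S'$ along $\alpha$ as long as $u_i\ge\sigma$. By the choice of $\sigma$, this holds on all of $\alpha$. Therefore $\sum_{i\text{ good at }x}\lambda_iu_i(y)\ge\frac\ell2e^{-S'^2}$. Integrating in $y$, we obtain
\[
\frac\ell2\,e^{-S'^2}\,\mm\big(B_R^{\xi^0}(x)\big)\le\sum_{i\text{ good at }x}\lambda_i\int h_i\le\ell S\,\mm(B_r^\xi(x)).\qedhere
\]
\end{proof}

\section{Structure of limit spaces}\label{sec:limit}
We deduce Theorem \ref{thm:main} from the following sequential statement.

\begin{theorem}\label{thm:limit}
Let $(M_j,g_j)$ be $n$-manifolds with $\delta_K(M_j)\to0$. Up to a subsequence, there are smooth $\xi_j\ge1$ with $\|\xi_j-1\|_2\to0$ and with the following property. Let $A_j\subset M_j$ be Borel sets with $\liminf_j\mm_j(A_j)>0$. Then, along a further subsequence, there are $x_j\in A_j$ such that
\[
(M_j,\sfd_{\xi_j},\mu_j,x_j),\qquad\text{where }\mu_j=\mm_j/\mm_j\big(B_1^{\xi_j}(x_j)\big),
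\]
converges to a pointed $\RCD(K,n)$ space. If $S_t$ is the heat flow of the limit, then $P_th_j\to S_th$ strongly whenever $h_j\to h$ strongly.
\end{theorem}

\subsection{Choice of the conformal factor and of the base points}
We choose $\xi_j$ so that no further small perturbation increases the distances. This is an asymptotic version of the maximal metrics studied in \cite{CrS20}.

\begin{lemma}\label{lem:points}
In the setting of Theorem \ref{thm:limit}, one can choose a subsequence and the functions $\xi_j$, and then points $x_j\in A_j$, so that the following hold for every $R>0$. Here $B_R=B_R^{\xi_j}(x_j)$.
\begin{itemize}
\item[\rm i)] The pointed spaces form a precompact sequence, and $\limsup_j\mu_j(B_R)\le Ce^{CR^2}$ with $C$ independent of $R$.
\item[\rm ii)] $\int_{B_R}(\xi_j-1)^2\,\d\mu_j\to0$.
\item[\rm iii)] If $|h_j|\le\one_{B_R}$ and $t>0$ is rational, then $\int_{B_R}Q_t(h_j)^+\,\d\mu_j\to0$.
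\item[\rm iv)] If $\zeta_j\ge0$ is continuous, vanishes outside $B_R$, and $\int\zeta_j^2\,\d\mu_j\to0$, then $\sfd_{\xi_j+\zeta_j}-\sfd_{\xi_j}\to0$ in $\mu_j\otimes\mu_j$-measure on $B_R\times B_R$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to consider integers $R\ge1$.

\noindent\textsc{Step 1: The conformal factor}. Take $\xi_j^0$ from Proposition \ref{prop:doubling}, and denote its balls by $B^0_R(y)$. Define a probability measure on $M_j\times M_j$ and a functional by
\[
\d\pi_j(y,z)=\sum_{R\ge1}2^{-R}\,\frac{\one_{B_R^0(y)}(z)}{\mm_j(B_R^0(y))}\,\d\mm_j(z)\,\d\mm_j(y),\qquad\mathcal F_j(\xi)=\int e^{-\sfd_\xi}\,\d\pi_j .
\]
Let $\phi_j(s)$ be the infimum of $\mathcal F_j(\xi)$ over continuous $\xi\ge\xi_j^0$ with $\|\xi-\xi_j^0\|_2\le s$. The functions $\phi_j$ are non-increasing with values in $[0,1]$, so a subsequence converges pointwise to some $\phi$. Take almost minimizers for values $s_j$ that tend to zero slowly, and enlarge them slightly to make them smooth. We get $\xi_j\ge\xi_j^0$ with
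\[
\|\xi_j-1\|_2\to0,\qquad\limsup_j\mathcal F_j(\xi_j)\le\phi(0^+).
\]
Given $\theta>0$, choose $\kappa=\kappa(\theta)$ with $\phi(0^+)-\phi(2/\sqrt\kappa)<\theta^2$. Then, for large $j$ and all continuous $\zeta\ge0$,
\begin{equation}\label{eq:maximal}
\mathcal F_j(\xi_j)-\mathcal F_j(\xi_j+\zeta)-\kappa\|\zeta\|_2^2\le\theta^2 .
\end{equation}
Indeed, the left-hand side is negative unless $\|\zeta\|_2\le1/\sqrt\kappa$. From now on, $B_R(y)$ denotes a ball of $\sfd_{\xi_j}$.

\noindent\textsc{Step 2: From global to local errors}. Fix $R$ and $\theta$. Call a function $W\colon M_j\to[0,\infty)$ \emph{small} if $\sum_iW(y_i)\le\theta^2$ whenever the balls $B_R(y_i)$ are pairwise disjoint. In that case,
\begin{equation}\label{eq:vitali}
W(y)\le\theta\,\mm_j(B_{2R}(y))
\end{equation}
outside a set of measure at most $\theta$. To see this, take a maximal disjoint family of balls centered at points where \eqref{eq:vitali} fails. The doubled balls cover all such points.

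For fixed $r,t>0$ and large $j$, we claim that the following functions are small:
\begin{gather*}
W_1(y)=\mm_j\big(B_R(y)\setminus D_j(r,\theta^2)\big),\qquad W_2(y)=\int_{B_R(y)}(\xi_j-1)^2,\qquad W_3(y)=\sup_h\int_{B_R(y)}Q_t(h)^+,\\
W_4(y)=\sup_\zeta\Big\{\int_{B_R(y)\times M_j}\big(e^{-\sfd_{\xi_j}}-e^{-\sfd_{\xi_j+\zeta}}\big)\,\d\pi_j-\kappa\|\zeta\|_2^2\Big\}.
\end{gather*}
The suprema run over $|h|\le\one_{B_R(y)}$, and over continuous $\zeta\ge0$ that vanish outside $B_R(y)$.

The claim is clear for $W_1$ and $W_2$. For $W_4$, apply \eqref{eq:maximal} to the sum of the competitors. For $W_3$, take competitors $h_i$ in disjoint balls and $q\in(0,1)$. Let $\epsilon_i$ be independent, equal to $1$ and to $-1$ with probability $q/2$ each, and zero otherwise. Put $H=\sum_i\epsilon_ih_i$, so that $|H|\le1$. Since $Q_t$ is quadratic and $Q_t(h)\ge-P_t(h^2)$,
\[
\frac2q\,\E\,Q_t(H)^+\ge\E\big[Q_t(H)\,\big|\,\epsilon_i=1\big]=Q_t(h_i)+q\sum_{l\ne i}Q_t(h_l)\ge Q_t(h_i)-q .
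\]
Hence $\sum_iW_3(y_i)\le q+\frac2q\sup_{|h|\le1}\|Q_t(h)^+\|_1$. The claim follows from \eqref{eq:BL}, with $q=\theta^2/2$.

\noindent\textsc{Step 3: The base points}. We impose countably many conditions on $x_j$. For each rational $r>0$, we require $x_j\in D_j(r,\eta_r)$. For each $R$ and all rational $r,t>0$, we require \eqref{eq:vitali} at $x_j$ for $W_1,\dots,W_4$, along a sequence of values $\theta\downarrow0$. We choose the numbers $\eta_r$ and $\theta$ so that the bounds on the exceptional measures add up to less than $\liminf_j\mm_j(A_j)$. Then there are $x_j\in A_j$ that satisfy each condition for all large $j$.

The first conditions give $\limsup_j\mu_j(B_R^0(x_j))\le Ce^{CR^2}$ and $\liminf_j\mu_j(B_r)>0$. Note that $B_R\subset B_R^0(x_j)$. For $y\in B_R\cap D_j(r,\theta^2)$, we have $1\le\mu_j(B^0_{R+1}(y))\le C'\mu_j(B_r(y))$, with $C'$ independent of $j$. So these points are covered by a bounded number of $2r$-balls. By the condition on $W_1$, the rest of $B_R$ has measure at most $\theta\mu_j(B_{2R})$. This proves i), by Section \ref{sec:conv}.

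The conditions on $W_2$ and $W_3$ give ii) and iii). Finally, on $B_R\times B_R$,
\[
\frac{\pi_j}{\mm_j(B_1)}\ge\frac{2^{-2R}}{\mu_j(B^0_{3R}(x_j))}\,\mu_j\otimes\mu_j ,
\]
so the conditions on $W_4$ give iv).
\end{proof}

\subsection{Proof of the structure theorem}
By Lemma \ref{lem:points} i), we may assume that the spaces converge, inside some $\Z$, to $(\X,\sfd,\mu,\bar x)$ with $\X={\rm supp}\,\mu$. The limit satisfies (R1).

\begin{lemma}\label{lem:lipschitz}
Let $u_j\in C^1(M_j)$ be uniformly bounded. Suppose that, for some $y\in\X$ and $r,L>0$,
\[
\int_{B_{4r}(y)}\big((|\nabla u_j|-L)^+\big)^2\,\d\mu_j\to0 .
\]
Then there is an $L$-Lipschitz $u\colon\Z\to\R$ such that, along a subsequence, $\int_{B_s(y)}|u_j-u|^2\,\d\mu_j\to0$ for every $s<r$.
\end{lemma}

\begin{proof}
Let $\zeta_j=\chi\,(|\nabla u_j|-L)^+/L$, where $\chi$ is a continuous cutoff function equal to $1$ on $B_{3r}(y)$ and to $0$ outside $B_{4r}(y)$. On $B_{3r}(y)$ we have $|\nabla u_j|\le L(\xi_j+\zeta_j)$. Hence, for $z,z'\in B_r(y)\cap M_j$,
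\[
|u_j(z)-u_j(z')|\le L\,\sfd_{\xi_j+\zeta_j}(z,z')\qquad\text{whenever }\sfd_{\xi_j+\zeta_j}(z,z')<3r .
\]
By Lemma \ref{lem:points} iv), $(|u_j(z)-u_j(z')|-L\sfd(z,z'))^+\to0$ in measure on $B_r(y)\times B_r(y)$.

The measures $({\rm id},u_j)_\sharp\mu_j$ on $\Z\times\R$ are tight on bounded sets, so a subsequence converges. Any two points $(z,p)$ and $(z',p')$ in the support of the limit, with $z,z'\in B_r(y)$, satisfy $|p-p'|\le L\sfd(z,z')$. Over $B_r(y)$, the limit is therefore concentrated on the graph of an $L$-Lipschitz function $u$, which we extend to $\Z$. Testing the convergence with $|p-u(z)|^2$ times a cutoff function concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
\textsc{Step 1: The limit semigroup}. Let $\varphi\in\Lip_{bs}(\Z)$. On $M_j$ we have $|\nabla\varphi|\le\xi_j\lip\varphi$, and $\lip\varphi$ is upper semicontinuous. Lemma \ref{lem:points} ii) gives
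\begin{equation}\label{eq:limsup}
\limsup_j\int|\nabla\varphi|^2\,\d\mu_j\le\int(\lip\varphi)^2\,\d\mu .
\end{equation}
Let $t$ be rational. Since $a_t|\nabla P_t\varphi|^2\le\frac12\|\varphi\|_\infty^2+Q_t(\varphi)^+$, Lemma \ref{lem:points} iii) shows that Lemma \ref{lem:lipschitz} applies to $P_t\varphi$ on every ball.

No $L^2$ mass escapes to infinity. Indeed, for large $R$, the function $\chi=1\wedge(\sfd(\cdot,x_j)/R-1)^+$ vanishes on the support of $\varphi$. By Lemma \ref{lem:points} ii),
\[
\frac{\d}{\d s}\int\chi^2(P_s\varphi)^2\,\d\mu_j\le2\int|\nabla\chi|^2(P_s\varphi)^2\,\d\mu_j\le\frac2{R^2}\int\varphi^2\,\d\mu_j+o(1),
\]
uniformly in $s$. Hence $P_t\varphi$ converges strongly along a subsequence.

By a diagonal argument, this holds for all rational $t$ and for a countable set of $\varphi$ that is dense in $L^2(\mu)$. The $P_t$ are contractions, and $t\mapsto P_t\varphi$ is equicontinuous in $L^2(\mu_j)$ by \eqref{eq:limsup}. So there are operators $S_t$, for all $t\ge0$, such that $P_th_j\to S_th$ strongly whenever $h_j\to h$ strongly. They form a strongly continuous, symmetric, sub-Markovian semigroup. Let $\Delta$ be its generator and $\mathcal E$ its Dirichlet form.

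For $t>0$, the operator $\Delta P_t$ is the limit of its difference quotients in norm, uniformly in $j$. Thus $\Delta P_th_j\to\Delta S_th$ strongly. Moreover,
\begin{equation}\label{eq:liminf}
\mathcal E(h)=\sup_{t>0}\frac1t\int h\,(h-S_th)\,\d\mu\le\liminf_j\int|\nabla h_j|^2\,\d\mu_j .
\end{equation}
By \eqref{eq:limsup}, \eqref{eq:liminf} and the lower semicontinuity of $\mathcal E$, we have $\mathcal E\le\Ch$.

\noindent\textsc{Step 2: Pointwise estimates}. Let $h\in L^2(\mu)\cap L^\infty(\mu)$, let $h_j\to h$ strongly with a uniform bound, and let $t$ be rational. The maps $Q_t$ are uniformly bounded from $L^2(\mu_j)$ to $L^1(\mu_j)$. By approximation, Lemma \ref{lem:points} iii) therefore gives $\int_{B_R}Q_t(h_j)^+\,\d\mu_j\to0$ for every $R$. By Lemma \ref{lem:lipschitz}, $S_th$ has a Lipschitz representative, and so does $S_t(h^2)$. We work with these representatives. Put
\[
\mathcal V=\tfrac12S_t(h^2)-\tfrac12(S_th)^2,
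\]
and let $\mathcal V_j$ be the corresponding function on $M_j$. Suppose that $L>0$ and that $\mathcal V\le a_tL^2$ on $B_{5r}(y)\cap\X$. By strong convergence,
\[
a_t\int_{B_{4r}(y)}\big(|\nabla P_th_j|^2-L^2\big)^+\,\d\mu_j\le\int_{B_{4r}(y)}\Big(Q_t(h_j)^++(\mathcal V_j-a_tL^2)^+\Big)\,\d\mu_j\to0 .
\]
By Lemma \ref{lem:lipschitz}, we have shown that
\begin{equation}\label{eq:local}
\mathcal V\le a_tL^2\ \text{ on }B_{5r}(y)\cap\X\quad\Longrightarrow\quad S_th\text{ is $L$-Lipschitz on }B_r(y)\cap\X .
\end{equation}
Since $\mathcal V$ is continuous, it follows that $a_t(\lip S_th)^2\le\mathcal V$ on $\X$.

If also $\Delta h\in L^2(\mu)\cap L^\infty(\mu)$, then $\Delta S_th=S_t\Delta h$ is continuous. The same argument, applied to $\mathcal V-\frac2nb_t(\Delta S_th)^2$, then gives
\begin{equation}\label{eq:limitBE}
a_t(\lip S_th)^2+\tfrac2nb_t(\Delta S_th)^2\le\mathcal V .
\end{equation}

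\noindent\textsc{Step 3: Conclusion}. For bounded $h\in L^2(\mu)$, Step 2 gives
\[
a_t\,\Ch(S_th)\le\int\mathcal V\,\d\mu\le\tfrac12\int\big(h^2-(S_th)^2\big)\,\d\mu\le t\,\mathcal E(h).
\]
Letting $t\downarrow0$, we get $\Ch(h)\le\mathcal E(h)$. By truncation this holds for all $h$. Thus $\Ch=\mathcal E$, which proves (R2) and shows that $S_t$ is the heat flow of $\X$.

The functions allowed in \eqref{eq:limitBE} are dense in $L^2(\mu)$, since they include the resolvents of bounded functions. So \eqref{eq:BE} holds for rational $t$, and by continuity for all $t$. This is (R4).

Finally, let $h$ be bounded, with $\Ch(h)<\infty$ and $|Dh|\le1$. By \eqref{eq:locP}, $\mathcal V\le e^{-2Kt}a_t$ on $\X$. Using \eqref{eq:local} with $r$ arbitrarily large, we see that $S_th$ is $e^{-Kt}$-Lipschitz. Letting $t\downarrow0$ proves (R3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the statement fails for some $\eps$. Take counterexamples with $\delta_K(M_j)\to0$, and let $\xi_j$ be given by Theorem \ref{thm:limit}. Let $A_j$ be the open set of points at which the normalized pointed space has distance greater than $\eps$ from the class of normalized pointed $\RCD(K,n)$ spaces. For large $j$ we must have $\mm_j(A_j)>\eps$. Theorem \ref{thm:limit} gives points $x_j\in A_j$ with an $\RCD(K,n)$ limit. This limit satisfies $\mu(B_1(\bar x))=1$, because its spheres are negligible. This is a contradiction.
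\end{proof}

\section{Myers' diameter estimate and spectral convergence}\label{sec:conseq}
In this section, balls refer to the modified distances.

\subsection{Proof of the diameter estimate}
\begin{proof}[Proof of Theorem \ref{thm:myers}]
Let $D=\pi\sqrt{(n-1)/K}$, $\eta=(\eps\wedge1)/4$ and $R=2D+4$. Apply Theorem \ref{thm:main} with a small $\eps'$ in place of $\eps$. We use the theorems of Bishop-Gromov and Myers on $\RCD(K,n)$ spaces, and the compactness of this class. They show that every $x\in\mathcal G$ satisfies
\[
\mm(B_R(x))\le C\,\mm(B_\eta(x)),\qquad\mm\big(B_R(x)\setminus B_{D+\eta}(x)\big)\le o(1)\,\mm(B_1(x)),
\]
where $C=C(n,K,\eta)$ and $o(1)\to0$ as $\eps'\downarrow0$. If $x,y\in\mathcal G$ and $D+2\eta\le\sfd_\xi(x,y)\le2D+3$, then
\[
\mm(B_1(x))\le\mm(B_R(y))\le C\,\mm(B_\eta(y))\le o(1)\,\mm(B_1(x)),
\]
which is impossible for small $\eps'$. Hence $\mathcal G$ splits into finitely many sets $\mathcal G_i$ of $\sfd_\xi$-diameter at most $D+2\eta$, at mutual distance at least $2D+3$.

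By the coarea formula,
\[
\int_0^\eta\mathcal H_g^{n-1}\big(\{\sfd_\xi(\cdot,\mathcal G)=s\}\big)\,\d s\le\int_{M\setminus\mathcal G}\xi\,\d\Vol_g\le2\eps'\,\Vol_g(M).
\]
So, for some $s\in(0,\eta)$, the sets $\Omega_i=\{\sfd_\xi(\cdot,\mathcal G_i)<s\}$ have total boundary area at most $2\eps'\Vol_g(M)/\eta$. They cover $\mathcal G$. Their diameters are at most $D+4\eta$ for $\sfd_\xi$, and hence also for $g$.

Pick $x_i\in\mathcal G_i$. The balls $B^i=B_{D+1}(x_i)$ are disjoint, and $B^i\cap\mathcal G\subset\Omega_i\subset B^i$. We discard the indices with $\mm(B^i\setminus\Omega_i)>\sqrt{\eps'}\,\mm(B^i)$, which removes measure at most $\sqrt{\eps'}$. With normalized measures, each remaining $\Omega_i$ is $o(1)$-close to $B^i$, and $B^i$ is $o(1)$-close to an $\RCD(K,n)$ space. It remains to take $\eps'$ small.
\end{proof}

\subsection{Proof of spectral convergence}
\begin{proof}[Proof of Theorem \ref{thm:spectral}]
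Apply Theorem \ref{thm:limit} with $A_j=M_j$. By Jensen's inequality, \eqref{eq:LSI} implies
\begin{equation}\label{eq:FK}
\log\frac1{\mm_j(\{u\ne0\})}\int u^2\le A\int|\nabla u|^2 .
\end{equation}
Take $u=(1-\sfd(\cdot,x_j))^+$. By Lemma \ref{lem:points} i) and ii), its Rayleigh quotient is bounded, so $\inf_j\mm_j(B_1(x_j))>0$. Along a subsequence, $\mm_j$ therefore converges locally to a positive multiple $\mm$ of $\mu$, with $\mm(\X)\le1$.

Next take $u=(1-\sfd(\cdot,y))^+$ with $y\in\X$, and pass to the limit in \eqref{eq:FK}. The Bishop-Gromov inequality on $\X$ bounds the limiting Rayleigh quotient. Hence $\mm(B_1(y))$ is bounded below independently of $y$. It follows that $\X$ is bounded, and thus compact.

Inequality \eqref{eq:LSI} also implies a uniform Poincar\'e inequality. Apply it to a function in $\Lip_{bs}(\Z)$ that equals $1$ near $\X$, and use \eqref{eq:limsup}. This gives $\mm(\X)-\mm(\X)^2\le0$. So $\mm(\X)=1$, and the convergence holds in the measured Gromov sense.

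Now let $u_j$ be bounded in $W^{1,2}(M_j)$. By \eqref{eq:LSI}, $u_j$ is uniformly approximated in $L^2$ by its truncations $\bar u_j$. Moreover, $\|\bar u_j-P_t\bar u_j\|_2\le C\sqrt t$. By \eqref{eq:BL} and Lemma \ref{lem:lipschitz}, $P_t\bar u_j$ has a strongly convergent subsequence. Hence so does $u_j$. The energies are lower semicontinuous by \eqref{eq:liminf}. They converge along the sequences $P_th_j\to S_th$, whose limits are dense in the domain of $\Ch$. The min-max principle now gives the convergence of the eigenvalues.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}\rm
Let $n\ge3$, and join two fixed points of a flat torus by a handle of size $r$. Then $\delta_0=O(r^{n-2})$. For the unmodified distance, the limit as $r\downarrow0$ is the torus with the two points identified, which is not an $\RCD$ space. So the conformal factor cannot be omitted.

Next, take a flat surface of genus two with two cone points of angle $4\pi$, and smooth them at scale $r$. Then $\int|\Ric|^p=O(r^{2-2p})$, which tends to zero for every $p<1$. Let $\xi_r\ge1$ tend to $1$ in $L^2$. Averaging over families of curves that avoid the cone points shows that $\sfd_{\xi_r}$ converges in measure to the flat distance. Geodesics of the limit branch at the cone points, and its tangent cones there are not $\RCD(0,2)$. Hence Theorem \ref{thm:main} fails for every exponent $p<1$. Products with flat tori give the same conclusion in all dimensions.\fr
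\end{remark}

\end{document}
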